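\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\title[Degree one maps and reduced Floer homology]
{Degree one maps can increase reduced Heegaard Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\del}{\partial}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\HFhat}{\widehat{\mathit{HF}}}
\newcommand{\HFred}{\mathit{HF}_{\mathrm{red}}}
\newcommand{\HFodd}{\mathit{HF}^{+}_{\mathrm{odd}}}

\newtheorem{THM}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\begin{document}

\begin{abstract}
Karakurt and Lidman conjectured that if there is a map of non-zero degree between two integer homology spheres, then the reduced Heegaard Floer homology of the source has rank at least that of the target. We show that this is false. There are degree one maps from hyperbolic homology spheres to Brieskorn spheres for which the inequality fails by an arbitrarily large amount.

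The examples come from replacing a genus two handlebody in a Seifert fibered space by another piece with the same boundary. We show that the effect on Floer homology is governed by three knots, obtained by capping off the piece, and we construct pieces for which these knots are prescribed.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A map of non-zero degree $Y\to Y'$ between closed oriented 3--manifolds suggests that $Y$ is at least as complicated as $Y'$. The first Betti number and the simplicial volume both confirm this. Heegaard Floer homology, introduced by Ozsv\'ath and Szab\'o, offers two more measures of complexity: the rank of $\HFhat(Y)$, and the rank of the reduced group $\HFred(Y)$.

In~\cite{KL} Karakurt and Lidman proved that a map $f\colon Y\to Y'$ between Seifert fibered homology spheres satisfies $\operatorname{rank}\HFred(Y)\geq|\deg f|\operatorname{rank}\HFred(Y')$. They then conjectured~\cite[Conjecture~9.4]{KL} that every map of non-zero degree $Y\to Y'$ between integer homology spheres gives inequalities
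\begin{align}
\operatorname{rank}\HFred(Y)&\geq\operatorname{rank}\HFred(Y'),\label{eq:red}\\
\operatorname{rank}\HFhat(Y)&\geq\operatorname{rank}\HFhat(Y').\label{eq:hat}
\end{align}

Later work has supported the conjecture. Karakurt, Lidman, and Tweedy sharpened the Seifert fibered case in~\cite{KLT}. For degree one maps that collapse a knot exterior to a solid torus, inequality~\eqref{eq:hat} was proved by Hanselman, Rasmussen, and Watson~\cite{HRW}; see also Bagherifard and Eftekhary~\cite{BE}, and Binns and Ghosh~\cite{BG}. There are related inequalities for regular covers of prime power degree, due to Lidman and Manolescu~\cite{LM}, and for branched double covers, due to Hendricks, Lidman, and Lipshitz~\cite{HLL}.

These results rely on a fibration, a symmetry, or a splitting along a torus. Here we consider degree one maps that collapse a piece bounded by a surface of genus two, and we show that \eqref{eq:red} fails for them.

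\subsection{Results}

Floer groups have coefficients in $\QQ$ or in $\ZZ/2$, and everything below holds for either choice. Over $\QQ$, dimension is the rank used in~\cite{KL}. Our main result is the following.

\begin{THM}
\label{thm:main}
There are a constant $C$ and knots $J_m\subset S^3$, for $m\geq 2$, with the following properties. For $q\geq 1$ consider the integer homology spheres
\[
Y_{m,q}=S^3_{1/q}(J_m),\qquad Y'_{m,q}=-\Sigma\bigl(m,\,m+1,\,qm(m+1)+1\bigr).
\]
\begin{enumerate}
\item There is a degree one map $Y_{m,q}\to Y'_{m,q}$.
\item The reduced Floer groups satisfy
\begin{align*}
\dim\HFred(Y'_{m,q})&=q\binom{m+2}{4},\\
\dim\HFred(Y_{m,q})&\leq q\binom{m+2}{4}-q(6m-C).
\end{align*}
\item If $m$ is sufficiently large, then $Y_{m,q}$ is hyperbolic for every $q$.
\end{enumerate}
In particular, inequality~\eqref{eq:red} fails whenever $6m>C$.
\end{THM}

The examples are built by cutting and pasting. Let $P$ be a pair of pants with boundary circles $c_1,c_2,c_3$, and let $E_0=P\times S^1$. We remove the handlebody $H=P\times[0,1]$ from $E_0$, and insert a \emph{piece}. This is a manifold $M$ with $\del M=\del H$, together with a homology equivalence $M\to H$ which is the identity on the boundary. Call the result $E$. A triple of integers $n=(n_1,n_2,n_3)$ determines Dehn fillings $E(n)$ and $E_0(n)$, and a degree one map $E(n)\to E_0(n)$. Both fillings have first homology of order $|D(n)|$, where
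\[
D(n)=n_1n_2+n_2n_3+n_3n_1.
\]

Our way of comparing them resembles a construction of Zarev~\cite{Zar}. He recovers the homology of the bordered invariant of a manifold from the sutured Floer groups obtained by closing it off with a finite list of standard caps. In the same spirit, we read the effect of inserting $M$ from three capped-off manifolds. The $i$--th cap is a 2--handle attached along $c_i$, and in our examples it turns $M$ into the exterior of a knot $K_i\subset S^3$. We then say that $E$ has \emph{type} $(K_1,K_2,K_3)$. We work with $\HF^+$ and use the surgery exact triangle.

Write $\lambda$ for the Casson--Walker invariant, and $a_2(K)=\frac12\Delta_K''(1)$. An \emph{$L$--space knot} is a knot with a positive $L$--space surgery, possibly the unknot $O$.

\begin{THM}
\label{thm:formula}
Suppose $E$ has type $(K_1,K_2,K_3)$, where each $K_i$ is an $L$--space knot. Let $\Omega$ be the set of $n\in\ZZ^3$ such that $D(n)>0$, and
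\[
n_j+n_k\geq\max\{1,\,2g(K_i)-1\}\quad\text{whenever }\{i,j,k\}=\{1,2,3\}.
\]
There are constants $e(E)$ and $c(E)$ such that, for all $n\in\Omega$,
\begin{align*}
\dim\HFodd(E(n))&=e(E),\\
D(n)\bigl(\lambda(E(n))-\lambda(E_0(n))\bigr)&=\sum_{i=1}^3 n_i\,a_2(K_i)+c(E).
\end{align*}
\end{THM}

Up to the correction term, the Casson invariant is the Euler characteristic of $\HFred$. A drop in the Casson invariant usually says nothing about rank, because the odd part of $\HFred$ may grow. The first equation rules this out. Moreover, $\Omega$ contains triples with $n_3$ very negative. So we would like $K_1$ and $K_2$ to be trivial, and $K_3$ to be a non-trivial $L$--space knot. This can be arranged.

\begin{THM}
\label{thm:caps}
For every knot $K$ with Arf invariant zero, there is a piece whose three capped-off manifolds are the exteriors of $O$, $O$, and $K$.
\end{THM}

Without the map to $H$, this is contained in Kinoshita's theorem that the three constituent knots of a theta curve can be prescribed~\cite{Kin}. To obtain the map, we refine Kauffman's classification of knots up to pass moves~\cite{Kau}, and perform each move by a surgery that is visible to only one of the caps. Theorem~\ref{thm:main} follows by taking $K$ to be the torus knot $T_{2,7}$, for which $a_2=6$.

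\subsection{Further remarks and questions}

Fix $m$ with $6m>C$, and let $q$ grow. Then the ranks of the targets tend to infinity, while the ratio of source to target stays below a constant smaller than one. So \eqref{eq:red} cannot be repaired by an error term of lower order. We do not know whether the ratio can be made arbitrarily small. We have also not computed $C$.

It is instructive to compare with the piece obtained by tying a non-trivial $L$--space knot $K$ in one strand. The map to $H$ then collapses a knot exterior to a solid torus. The type is $(K,O,K)$, up to order, and the linear term in Theorem~\ref{thm:formula} is $(n_1+n_3)a_2(K)$, which is positive on $\Omega$. To get a negative term we need a knot that is seen by one cap alone.

Our argument does not decide inequality~\eqref{eq:hat}. The rank of $\HFhat$ depends on the number of cyclic summands of $\HFred$ under the action of $U$, whereas we control their total length.

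\subsection*{Organization}
Section~\ref{sec:topology} defines pieces, caps, and fillings. Section~\ref{sec:floer} collects the facts we need about Floer homology and the Casson--Walker invariant. Theorems~\ref{thm:formula} and~\ref{thm:caps} are proved in Sections~\ref{sec:fillings} and~\ref{sec:caps}, and Theorem~\ref{thm:main} in Section~\ref{sec:examples}. Appendix~\ref{sec:pass} contains the refinement of Kauffman's theorem.

\section{Topological preliminaries}
\label{sec:topology}

\begin{rmk}
Manifolds are compact and oriented, and diffeomorphisms preserve orientation. Whenever the indices $i,j,k$ appear together in connection with $P$, we have $\{i,j,k\}=\{1,2,3\}$.
\end{rmk}

\subsection{Pieces and caps}

Orient $c_1,c_2,c_3$ as the boundary of $P$, and let $h$ be the circle fiber of $E_0=P\times S^1$. Orient $E_0$ so that, on each boundary torus, the pair $(c_i,h)$ has the same intersection sign as the meridian and longitude on the boundary of a knot exterior. Thus if we fill along $c_i$, the curves $nc_i+h$ are the framings of the core, and replacing $n$ by $n+1$ raises the framing by one. We regard $H=P\times[0,1]$ as a submanifold of $E_0$.

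\begin{defn}
A \emph{piece} is a connected 3--manifold $M$ with $\del M=\del H$, together with a map $f\colon M\to H$ which is the identity on the boundary and induces an isomorphism on integral homology.

We write $M(i)$ for the result of attaching the \emph{cap} $D^2\times[0,1]$ to $M$ along $c_i\times[0,1]$.
\end{defn}

The boundary of $M(i)$ is a torus, containing the two parallel annuli $c_j\times[0,1]$ and $c_k\times[0,1]$. We say that \emph{$M(i)$ is the exterior of $K$} if there is a diffeomorphism to the exterior of the knot $K\subset S^3$ taking the cores of these annuli to meridians. For example, each $H(i)$ is the exterior of $O$.

\subsection{Closures and fillings}

\begin{defn}
A \emph{marked exterior} is a connected 3--manifold $E$ with $\del E=\del E_0$, together with a map $\varphi\colon E\to E_0$ which is the identity on the boundary and induces an isomorphism on integral homology.

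For $n\in(\ZZ\cup\{\infty\})^3$, let $E(n)$ be the result of filling the $i$--th boundary torus along $n_ic_i+h$ if $n_i\in\ZZ$, and along $c_i$ if $n_i=\infty$.
\end{defn}

Suppose we fill some of the boundary tori of $E$ and $E_0$ along the same slopes. Then $\varphi$ extends by the identity over the solid tori, and the extension is a homology equivalence of degree one. The group $H_1(E_0)$ has generators $c_1,c_2,c_3,h$, and the single relation $c_1+c_2+c_3=0$. It follows that
\begin{equation}
\label{eq:orders}
|H_1(E(n))|=
\begin{cases}
|D(n)| &\text{if $n\in\ZZ^3$,}\\
|n_j+n_k| &\text{if $n_i=\infty$ and $n_j,n_k\in\ZZ$,}
\end{cases}
\end{equation}
where an infinite group is given order zero.

\begin{defn}
\label{def:type}
A marked exterior $E$ has \emph{type} $(K_1,K_2,K_3)$ if
\[
E(n)\cong S^3_{n_j+n_k}(K_i)\qquad\text{whenever $n_i=\infty$ and $n_j,n_k\in\ZZ$.}
\]
\end{defn}

We will prove Theorem~\ref{thm:formula} for all marked exteriors with a type in this sense.

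\begin{lem}
\label{lem:closure}
Let $M$ be a piece such that $M(i)$ is the exterior of $K_i$, for $i=1,2,3$. Then its closure $E=\overline{E_0\setminus H}\cup M$ is a marked exterior of type $(K_1,K_2,K_3)$. In particular, $E_0$ has type $(O,O,O)$.
\end{lem}
\begin{proof}
Extending $f$ by the identity gives $\varphi$. It is a homology equivalence by the Mayer--Vietoris sequence and the five lemma.

Fill the $i$--th torus along $c_i$. The result is $M(i)\cup(A\times I)$, where $A=P\cup_{c_i}D^2$ is an annulus, and $I$ is the closure of $S^1\setminus[0,1]$. Next fill the $k$--th torus along $n_kc_k+h$. The curve $c_k$ is a longitude of the filling solid torus, so the union $W$ of this solid torus with $A\times I$ is again a solid torus with longitude $c_k$. It meets $M(i)$ in the annulus $\del M(i)\setminus(c_j\times(0,1))$, whose core is $c_k$. Attaching a solid torus along a longitudinal annulus does not change a manifold. Hence $M(i)\cup W$ is the exterior of $K_i$, with meridian $c_j$.

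By our orientation convention, the last filling is surgery on $K_i$ with coefficient $n_j+s$, where $s$ does not depend on $n_j$. Equation~\eqref{eq:orders} shows that $s=n_k$.
\end{proof}

Some of the fillings are surgeries on knots in $S^3$. Let $T_m$ denote the negative torus knot $T_{m,-(m+1)}$.

\begin{lem}
\label{lem:knots}
Suppose $E$ has type $(K_1,O,K_3)$, and $m\geq 2$. Filling the first and third tori with $n_1=m+1$ and $n_3=-m$ gives the exterior of a knot $J_m(E)\subset S^3$, with meridian $c_2$ and longitude $m(m+1)c_2+h$. Moreover $J_m(E_0)=T_m$, and for every $q$ there is a degree one map
\[
S^3_{1/q}(J_m(E))\to S^3_{1/q}(T_m).
\]
\end{lem}
\begin{proof}
We have $E(m+1,\infty,-m)\cong S^3_1(O)=S^3$, which defines the knot and identifies its meridian. Since $D(m+1,n_2,-m)=n_2-m(m+1)$, the longitude is as stated. For $E_0$ the exterior is Seifert fibered over a disc, with singular fibers of orders $m$ and $m+1$. So the knot is $T_{m,\pm(m+1)}$. The fiber $h$ has slope $-m(m+1)$, so the sign is negative. Finally, $\varphi$ matches meridians and longitudes, and therefore extends over the surgeries.
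\end{proof}

\section{Floer homology and the Casson--Walker invariant}
\label{sec:floer}

\subsection{Parity}

Let $Y$ be a rational homology sphere. The group $\HF^+(Y)$, summed over all $\mathrm{Spin}^c$ structures, has a $\ZZ/2$--grading in which the image of $\HF^\infty(Y)$ is even. The quotient by this image is $\HFred(Y)$. Thus $\HFodd(Y)$ is finite dimensional, and is the odd part of $\HFred(Y)$. We call $Y$ an \emph{$L$--space} if $\HFred(Y)=0$. If $K$ is an $L$--space knot, then $S^3_p(K)$ is an $L$--space for all integers $p\geq\max\{1,2g(K)-1\}$, by~\cite{OS:rational}. Positive torus knots are $L$--space knots.

We normalize $\lambda$ to be half of Walker's invariant~\cite{Wal}, so that
\begin{equation}
\label{eq:casson}
\lambda(S^3_{p/q}(K))-\lambda(S^3_{p/q}(O))=\frac{q}{p}\,a_2(K).
\end{equation}
For an integer homology sphere, Ozsv\'ath and Szab\'o proved that $\lambda(Y)=\chi(\HFred(Y))-\frac12 d(Y)$, where $d$ is the correction term~\cite[Theorem~1.3]{OS:graded}. Equivalently,
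\begin{equation}
\label{eq:dimension}
\dim\HFred(Y)=\lambda(Y)+\tfrac12 d(Y)+2\dim\HFodd(Y).
\end{equation}
They also showed that $d(Y)\geq 0$ if $Y$ bounds a negative definite 4--manifold, and $d(Y)\leq 0$ if it bounds a positive definite one~\cite[Section~9]{OS:graded}.

\subsection{Surgery}

The three lemmas below are consequences of standard surgery formulas. The first follows the parity argument used for plumbed manifolds in~\cite{OS:plumbed}.

\begin{lem}
\label{lem:odd}
Let $Z$ be an $L$--space containing a framed knot. Let $Z_0$ be the result of surgery on it, and $Z_1$ the result of surgery with the framing raised by one. Suppose that $Z_0$ is a rational homology sphere, and that $|H_1(Z_1)|=|H_1(Z_0)|+|H_1(Z)|$. Then $\HFodd(Z_0)\cong\HFodd(Z_1)$.
\end{lem}
\begin{proof}
There is an exact triangle~\cite[Theorem~9.12]{OS:properties}
\[
\cdots\to\HF^+(Z)\xrightarrow{\ F\ }\HF^+(Z_0)\xrightarrow{\ F_0\ }\HF^+(Z_1)\xrightarrow{\ F_1\ }\HF^+(Z)\to\cdots,
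\]
in which each map is a signed sum, over $\mathrm{Spin}^c$ structures, of maps induced by a 2--handle cobordism. Let $r\in\QQ$ be the self-linking number of the framed knot. Then $|H_1(Z_0)|=|r|\,|H_1(Z)|$ and $|H_1(Z_1)|=|r+1|\,|H_1(Z)|$, so the hypotheses give $r>0$. The three handles are attached along framed knots with self-linking numbers $r$, $-1-1/r$, and $-1/(r+1)$. Thus the first cobordism is positive definite, and the other two are negative definite.

A cobordism with $b_2^+>0$ induces zero on $\HF^\infty$, by~\cite[Lemma~8.2]{OS:triangles}. Since $\HF^\infty(Z)\to\HF^+(Z)$ is onto, $F=0$. Each summand of $F_0$ and $F_1$ is homogeneous and induces an isomorphism on $\HF^\infty$, by~\cite[Section~9]{OS:graded}. So $F_0$ and $F_1$ preserve parity, and
\[
0\to\HF^+(Z_0)\to\HF^+(Z_1)\to\HF^+(Z)\to 0
\]
is an exact sequence of $\ZZ/2$--graded vector spaces. Its last term has no odd part.
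\end{proof}

\begin{lem}
\label{lem:q}
For any knot $J\subset S^3$ and any $q\geq 1$,
\[
\dim\HFred(S^3_{1/q}(J))=q\,a_2(J)+\tfrac12 d(S^3_1(J))+2q\dim\HFodd(S^3_1(J)).
\]
\end{lem}
\begin{proof}
By the rational surgery formula~\cite{OS:rational}, $\HF^+(S^3_{1/q}(J))$ is the homology of the cone of a map from $\bigoplus_{s\in\ZZ}(A_s^+)^{\oplus q}$ to a sum of copies of $\mathit{CF}^+(S^3)$. The complexes $A_s^+$ do not depend on $q$. The induced map on homology is onto~\cite[Section~2]{NW}, so $\HF^+(S^3_{1/q}(J))$ is its kernel.

Grade each $H_*(A_s^+)$ modulo two so that its tower is even. The components $v_s$ and $h_s$ of the map are homogeneous and are isomorphisms in high degrees. Hence they preserve parity, and the induced $\ZZ/2$--grading on the kernel is the usual one. Since $\HF^+(S^3)$ is even, the odd part of the kernel is $\bigoplus_s H_{\mathrm{odd}}(A_s^+)^{\oplus q}$. Therefore
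\[
\dim\HFodd(S^3_{1/q}(J))=q\dim\HFodd(S^3_1(J)).
\]
We also have $d(S^3_{1/q}(J))=d(S^3_1(J))$, by~\cite[Proposition~1.6]{NW}. Now apply \eqref{eq:casson} and~\eqref{eq:dimension}.
\end{proof}

\begin{lem}
\label{lem:additive}
Let $N\to N'$ be a map between rational homology solid tori, which is the identity on their common boundary torus and induces an isomorphism on integral homology. For a primitive class $a\in H_1(\del N)$ whose filling $N(a)$ is a rational homology sphere, set
\[
\delta(a)=|H_1(N(a))|\,\bigl(\lambda(N(a))-\lambda(N'(a))\bigr).
\]
Suppose $a$, $b$, and $a+b$ are such classes, and
\[
|H_1(N(a+b))|=|H_1(N(a))|+|H_1(N(b))|.
\]
Then $\delta(a+b)=\delta(a)+\delta(b)$.
\end{lem}
\begin{proof}
Let $l$ generate the kernel of $H_1(\del N)\to H_1(N)$. It also generates the kernel for $N'$. Walker's surgery formula~\cite[Theorem~5.1]{Wal} has the form
\[
\lambda(N(x))=\lambda(N(a))+\tau(a,x;l)+\frac{\langle a,x\rangle}{\langle a,l\rangle\langle x,l\rangle}\,\Gamma(N).
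\]
Here $\langle\cdot,\cdot\rangle$ is the intersection form of the torus, $\tau$ depends only on the three classes in that torus, and $\Gamma(N)$ depends only on $N$. Subtract the same formula for $N'$. The terms $\tau$ cancel, and we see that
\[
\langle x,l\rangle\bigl(\lambda(N(x))-\lambda(N'(x))\bigr)
\]
is a linear function of $x$. Now $|H_1(N(x))|$ is a fixed positive multiple of $|\langle x,l\rangle|$. The hypothesis on orders says that $\langle a,l\rangle$ and $\langle b,l\rangle$ have the same sign, and the lemma follows.
\end{proof}

\section{The fillings in terms of the caps}
\label{sec:fillings}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
For $n\in\Omega$ set
\[
\delta(n)=D(n)\bigl(\lambda(E(n))-\lambda(E_0(n))\bigr).
\]
Fix $n\in\Omega$ and an index $i$. Let $n'$ be obtained from $n$ by replacing $n_i$ with $n_i+1$, and let $n^\infty$ be obtained by replacing it with $\infty$. Put $p=n_j+n_k\geq 1$. Then
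\begin{equation}
\label{eq:step}
D(n')=D(n)+p,
\end{equation}
so $n'\in\Omega$.

The manifold $E(n^\infty)\cong S^3_p(K_i)$ is an $L$--space, by the definition of $\Omega$. The manifolds $E(n)$ and $E(n')$ are surgeries on the core of its $i$--th filling, with the second framing one higher than the first. By \eqref{eq:orders} and~\eqref{eq:step}, Lemma~\ref{lem:odd} applies, and gives
\[
\dim\HFodd(E(n'))=\dim\HFodd(E(n)).
\]

Next let $N$ and $N'$ be obtained from $E$ and $E_0$ by filling only the $j$--th and $k$--th tori. They are rational homology solid tori, since each has a rational homology sphere filling. Apply Lemma~\ref{lem:additive} with $a=c_i$ and $b=n_ic_i+h$. Using \eqref{eq:casson}, and the fact that $E_0$ has type $(O,O,O)$, we get
\[
\delta(n')-\delta(n)=p\,\bigl(\lambda(S^3_p(K_i))-\lambda(S^3_p(O))\bigr)=a_2(K_i).
\]

Thus neither $\dim\HFodd(E(n))$ nor $\delta(n)-\sum_i n_ia_2(K_i)$ changes when we raise a coordinate of $n\in\Omega$. Any two points of $\Omega$ are connected to their coordinatewise maximum by such steps. So both quantities are constant on $\Omega$.
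\end{proof}

\begin{rmk}
The manifold $E_0(1,1,1)$ is a circle bundle over $S^2$ with $|H_1|=3$, so it is a lens space. Therefore $e(E_0)=0$.
\end{rmk}

\section{Pieces with prescribed caps}
\label{sec:caps}

\subsection{Separated pass moves}

A \emph{band} in a diagram of a knot $K$ is a pair of adjacent strands with opposite orientations. A \emph{pass move} changes a crossing between two bands, so it changes four crossings of $K$.

\begin{defn}
A pass move is \emph{separated} if $K$ contains two disjoint arcs, one containing both strands of the first band, and the other containing both strands of the second.
\end{defn}

The inverse of a separated pass move is again separated. Kauffman showed that a knot with Arf invariant zero can be unknotted by pass moves~\cite{Kau}. We need the following refinement, which is proved in Appendix~\ref{sec:pass}.

\begin{prop}
\label{prop:pass}
A knot with Arf invariant zero is related to the unknot by a finite sequence of separated pass moves.
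\end{prop}

The reason for introducing these moves is that they can be performed on one capped-off manifold without disturbing the others.

\begin{prop}
\label{prop:lift}
Let $M$ be a piece such that $M(3)$ is the exterior of $K$. Suppose $K'$ is obtained from $K$ by a separated pass move. Then there is a piece $M'$ such that $M'(3)$ is the exterior of $K'$, and such that $M'(j)\cong M(j)$ relative to the boundary, for $j=1,2$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:caps}]
Start with the piece $H$. By Proposition~\ref{prop:pass} there is a sequence of separated pass moves from $O$ to $K$. Apply Proposition~\ref{prop:lift} to each move in turn.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lift}}

We use the usual surgery description of a crossing change between two bundles of strands, which is a basic clasper in the sense of~\cite{Hab}. There are embedded discs $D_1,D_2\subset S^3$ with the following properties:
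\begin{itemize}
\item $D_j$ meets $K$ transversely in two points of opposite sign, one on each strand of the $j$--th band.
\item $D_1\cap D_2$ is a single clasp arc, disjoint from $K$. In particular the curves $A_j=\del D_j$ form a Hopf link, and each meets the other disc once.
\item Surgery on $A_1\cup A_2$, with the framings given by the discs, turns $(S^3,K)$ into $(S^3,K')$.
\end{itemize}

Identify the exterior of $K$ with $M(3)$, and let $Q_j=D_j\cap M(3)$. This is a pair of pants, bounded by $A_j$ and two meridians of $K$. Let $\gamma=\{0\}\times[0,1]$ be the cocore of the third cap, so that $M$ is the complement of a neighborhood of $\gamma$ in $M(3)$. We are free to isotope $Q_1\cup Q_2$ in $M(3)$, and in particular across $\gamma$.

\emph{Step 1: moving the link into $M$.}
Since the move is separated, we can slide the discs along $K$ until both meridians in $\del Q_j$ lie in the annulus $C_j=c_j\times[0,1]$, for $j=1,2$. Let $\alpha_j\subset Q_j$ be an arc joining these two meridians, and let $\beta\subset Q_1\cup Q_2$ be an arc running from $\alpha_1$ to $\alpha_2$ through the clasp. We can shrink $Q_1\cup Q_2$ into an arbitrarily small neighborhood of the four meridians and the graph $G=\alpha_1\cup\beta\cup\alpha_2$. By general position $G$ misses $\gamma$, and the endpoints of $\gamma$ are not in $C_1\cup C_2$. So we may assume that $Q_1\cup Q_2\subset M$.

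\emph{Step 2: making $f(A_j)$ null-homotopic.}
Fix $j\in\{1,2\}$, and base $\pi_1(H)$ at the initial point of $\alpha_j$. Let $x$ be the class of the core of $C_j$. Let $w$ be the class of the path $f(\alpha_j)$, closed up by a path in $C_j$. The two points of $D_j\cap K$ have opposite signs, so $f(A_j)$ is freely homotopic to $xwx^{-1}w^{-1}$, up to orientation.

The quotient $\pi_1(H)/\langle\langle c_3\rangle\rangle$ is infinite cyclic, generated by $x$. Hence $w=ux^r$, where $r\in\ZZ$ and $u$ is a product of conjugates of $c_3^{\pm1}$. Take a short subarc of $\alpha_j$ near its initial point, and push it along a path in $M\setminus G$, and then across $\gamma$. This is an isotopy of $G$ in $M(3)$, and it multiplies $w$ on the left by a conjugate of $c_3^{\pm1}$. Both signs occur. All conjugates occur as well, because $\pi_1(\del H)\to\pi_1(H)$ is onto, and hence so is $f_*$.

After finitely many such moves, $w=x^r$. We carry $Q_1\cup Q_2$ along with $G$, and shrink it again so that it lies in $M$. The moves do not affect the other arc $\alpha_{3-j}$. Doing this for both values of $j$, we arrange that $f(A_1)$ and $f(A_2)$ are null-homotopic in $H$.

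\emph{Step 3: the new piece.}
Let $M'$ be the result of surgery on $A_1\cup A_2\subset M$. We extend $f$ as in Boileau and Wang~\cite{BW}. The meridian and the longitude of each $A_j$ map trivially to $\pi_1(H)$. Since $H$ is aspherical, the restriction of $f$ to the exterior of the link extends over the two new solid tori. This gives a map $f'\colon M'\to H$ which is the identity on the boundary.

By construction $M'(3)$ is the exterior of $K'$. So $M'$ is the exterior in $S^3$ of a connected graph with first Betti number two. By Alexander duality, $H_1(M')\cong\ZZ^2$ and $H_2(M')=0$. The map $f'$ is onto on $H_1$, because $H_1(\del H)\to H_1(H)$ is. Hence $f'$ is a homology equivalence, and $M'$ is a piece.

\emph{Step 4: the other two caps.}
Let $j\in\{1,2\}$. The two meridians in $\del Q_j$ bound disjoint discs in the $j$--th cap. Adding them to $Q_j$ gives an embedded disc in $M(j)$, bounded by $A_j$. This disc induces the surgery framing, and meets $A_{3-j}$ transversely in one point. So in $M(j)$ the curve $A_j$ is a zero-framed meridian of $A_{3-j}$. Such a pair cancels, by a slam dunk supported near the disc and $A_{3-j}$. Thus $M'(j)\cong M(j)$ relative to the boundary.
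\qed

\section{The counterexamples}
\label{sec:examples}

\subsection{Hyperbolic exteriors}

This subsection is needed only for part~(3) of Theorem~\ref{thm:main}. We use the following case of Kawauchi's theorem on almost identical imitations~\cite{Kaw}.

\begin{thm}[Kawauchi]
\label{thm:kawauchi}
Let $L$ be a non-empty link in a closed connected 3--manifold $X$. There are a link $L^*\subset X$ with hyperbolic exterior, and a degree one map $(X,L^*)\to(X,L)$, with the following properties:
\begin{itemize}
\item The map restricts to a diffeomorphism between tubular neighborhoods of the links, and to a homology equivalence between their exteriors.
\item If we delete a component of $L$ and the corresponding component of $L^*$, the resulting pairs are diffeomorphic.
\end{itemize}
\end{thm}

\begin{lem}
\label{lem:hyperbolic}
If there is a marked exterior of type $(K_1,K_2,K_3)$, then there is a hyperbolic one.
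\end{lem}
\begin{proof}
Let $E$ be the given marked exterior. Apply Theorem~\ref{thm:kawauchi} to $X=E(\infty,\infty,\infty)$, and the link $L$ formed by the three cores. The exterior $E^*$ of $L^*$ is hyperbolic, and the composition $E^*\to E\to E_0$ makes it a marked exterior.

Setting $n_i=\infty$ amounts to deleting the $i$--th component. A diffeomorphism between the remaining two-component links takes integral surgeries to integral surgeries, shifting each framing by a constant. So there is an integer $s$ such that $E^*(n)\cong S^3_{n_j+n_k+s}(K_i)$ for all $n_j,n_k\in\ZZ$. Equation~\eqref{eq:orders} forces $s=0$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Recall that $a_2(T_{p,r})=(p^2-1)(r^2-1)/24$, and that the Arf invariant is $a_2$ modulo two. Thus $T_{2,7}$ is an $L$--space knot of genus three, with $a_2=6$ and Arf invariant zero. By Theorem~\ref{thm:caps} and Lemmas~\ref{lem:closure} and~\ref{lem:hyperbolic}, there is a hyperbolic marked exterior $E$ of type $(O,O,T_{2,7})$. Set
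\[
J_m=J_m(E),\qquad C=c(E)+2e(E).
\]
Since $S^3_{1/q}(T_m)=-S^3_{-1/q}(T_{m,m+1})=Y'_{m,q}$, part~(1) follows from Lemma~\ref{lem:knots}.

For part~(2), consider the triple
\[
n=(m+1,\ m^2+m+1,\ -m).
\]
It satisfies $D(n)=1$, and
\[
n_2+n_3=m^2+1,\qquad n_1+n_3=1,\qquad n_1+n_2=m^2+2m+2\geq 5.
\]
So $n\in\Omega$, both for $E$ and for $E_0$. By Lemma~\ref{lem:knots}, $E(n)=S^3_1(J_m)$ and $E_0(n)=S^3_1(T_m)$.

We begin with the target. We have $a_2(T_m)=\binom{m+2}{4}$, and $\HFodd(S^3_1(T_m))=0$ because $e(E_0)=0$. We claim that $d(S^3_1(T_m))=0$. The trace of the surgery is positive definite, so $d\leq 0$. On the other hand, $T_m$ is obtained from the unknot by changing positive crossings to negative ones. These changes are realized by $-1$--surgeries on circles which have linking number zero with the unknot and with each other. So $S^3_1(T_m)$ is obtained from $S^3_1(O)=S^3$ by surgery on a link with negative definite linking matrix, and $d\geq 0$. Lemma~\ref{lem:q} now gives
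\[
\dim\HFred(Y'_{m,q})=q\binom{m+2}{4}.
\]

For the source, Theorem~\ref{thm:formula} and equation~\eqref{eq:casson} give
\[
\dim\HFodd(S^3_1(J_m))=e(E),\qquad a_2(J_m)=\binom{m+2}{4}-6m+c(E).
\]
Again $d(S^3_1(J_m))\leq 0$, because the trace is positive definite. By Lemma~\ref{lem:q},
\[
\dim\HFred(Y_{m,q})\leq q\left(\binom{m+2}{4}-6m+c(E)+2e(E)\right),
\]
which finishes part~(2).

Finally, $Y_{m,q}$ is the filling of $E$ along the slopes
\[
(m+1)c_1+h,\qquad \bigl(qm(m+1)+1\bigr)c_2+qh,\qquad -mc_3+h.
\]
If $m$ is large, these avoid any given finite set of slopes, for all $q\geq1$. Part~(3) follows from Thurston's hyperbolic Dehn filling theorem~\cite{Thu}.
\end{proof}

\appendix
\section{Unknotting by separated pass moves}
\label{sec:pass}

We follow Kauffman's argument~\cite{Kau}, while avoiding the one kind of band crossing that is not separated.

\begin{proof}[Proof of Proposition~\ref{prop:pass}]
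Let $S$ be a Seifert surface for $K$, with Seifert form $V$. Choose simple closed curves $a_1,b_1,\dots,a_g,b_g$ on $S$ forming a geometric symplectic basis, oriented so that $V(a_i,b_i)-V(b_i,a_i)=1$. Any such choice lets us draw $S$ as a disc with $2g$ thin bands following the curves. The feet of the bands occur in the order $a_1,b_1,a_1,b_1,\dots,a_g,b_g,a_g,b_g$. Changing a crossing between bands is a pass move on $K$. Two kinds of these moves are separated.
\begin{enumerate}
\item[(i)] \emph{A band crosses itself}, at points $s$ and $t$ of its core. The knot runs along the two edges of the band in opposite directions. So it meets the four strands in the cyclic order $s,t,t,s$.
\item[(ii)] \emph{Two bands with different indices cross.} The knot is a concatenation of $g$ arcs, and the $i$--th arc contains all four edges of the bands $a_i$ and $b_i$.
\end{enumerate}
We will use only these moves. Note that by introducing a curl in the band $a_i$ and changing its crossing, we can change $V(a_i,a_i)$ by $\pm2$, with either sign, and leave all other entries of $V$ unchanged.

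Since the Arf invariant is zero, the quadratic form $v\mapsto V(v,v)$ on $H_1(S;\ZZ/2)$ vanishes on a Lagrangian subspace. Every symplectic basis modulo two is represented by a geometric one. So we may choose the curves with all $V(a_i,a_i)$ even. Using (i), we make $V(a_i,a_i)=2$. A Dehn twist along $a_i$, applied to the curve $b_i$, now changes $V(a_i,b_i)$ by $\pm 2$. After changing our choice of $b_i$ in this way, and redrawing $S$, we may assume
\[
V(a_i,b_i)\in\{0,1\}\qquad\text{for all }i.
\]

Using (ii), we make bands of smaller index pass over bands of larger index. The surface is then a boundary connected sum of genus one surfaces $S_1,\dots,S_g$ lying in disjoint balls, and the entries $V(a_i,a_i)$ and $V(a_i,b_i)$ have not changed. It remains to unknot each $\del S_i$ by moves of kind (i).

First use these moves on $a_i$ to unknot its core, and to make $V(a_i,a_i)=0$. The union of this band with the disc of $S_i$ is then a flat unknotted annulus $R$. The core of the band $b_i$ is an arc in the complement of $R$, joining its two boundary circles. This complement has infinite cyclic fundamental group, and the homotopy class of the arc relative to its endpoints is determined by $V(a_i,b_i)$. The values $0$ and $1$ correspond, in some order, to the short arcs passing directly over and directly under $R$. A homotopy of the arc is realized by isotopies and self-crossing changes. So moves of kind (i) on $b_i$ turn its core into one of these two arcs.

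Now $\del S_i$ is a band sum of the two-component unlink along a trivial band, possibly with twists. This is the unknot.
\end{proof}

\end{document}
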